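# The one-dimensional Riesz gas with $-1<s<0$ is a unique crystal at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the Gibbs point processes of density one for the Riesz potential $-|x|^{-s}$ on the line, for all $-1<s<0$ and all temperatures. They are the mixtures of the translates of a single perturbed lattice of period one, whose displacements have tails $\exp(-\Theta(t^{2-s}))$. The gas in an interval with uniform background converges to one translate along odd particle numbers and to another along even ones. Its stationarized version and the periodic gas converge to the same limit. This extends the rigidity theorem of Dereudre and Digneaux from $-2<s\le-1$ to $-2<s<0$, disproves their conjectured transition, and answers a question of Pei. We also weaken the hypothesis of their general criterion for number rigidity.

## 1. Introduction

Fix $\beta>0$ and $a=-s\in(0,1)$, and let $g(r)=-|r|^a$.

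The *interval gas* $Q_n$ consists of $n$ points in $[-n/2,n/2]$ with density proportional to
$$\exp\Big(-\beta\Big[\sum_{i<j}g(z_i-z_j)+\sum_i\int_{-n/2}^{n/2}|z_i-y|^a\,dy\Big]\Big).$$
Its stationarization $Q_n^{\rm stat}$ is obtained by tiling $\mathbb R$ with independent copies and applying a uniform shift.

The *periodic gas* $Q_N^{\rm per}$ consists of $N$ points on $\mathbb R/N\mathbb Z$, extended periodically to $\mathbb R$. Its energy is $H_N=\sum_{i<j}g_N(z_i-z_j)$, where
$$g_N(r)=\lim_{L\to\infty}\sum_{|k|\le L}\big[g(r+kN)-g(kN)\big].$$
The function $g_N$ is even, continuous and $N$-periodic. The difference $g_N-g$ is convex on $(0,N)$ and tends to $0$ locally uniformly.

### 1.1 Previous results

For the Coulomb case $s=-1$, crystallization at all temperatures is due to Kunz [Ku] and Aizenman–Martin [AM]; see also Brascamp–Lieb [BL].

Dereudre and Digneaux [DD] consider the transport distance per unit length $\mathsf{Wass}_p$ to the randomly shifted lattice $P^{\mathbb Z}$. They prove two theorems.

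* [DD, Theorem 2.1]. A stationary point process at finite $\mathsf{Wass}_1$ distance from $P^{\mathbb Z}$ is *number rigid*: the number of points in a bounded set is determined by the configuration outside it. It also has a *cyclic factor* in the sense of [AGL]: it is the uniform mixture of the mutually singular translates of a $\mathbb Z$-stationary process.
* [DD, Theorem 2.7]. For $-2<s\le-1$, every accumulation point of $(Q_n^{\rm stat})$ is at finite $\mathsf{Wass}_2$ distance from $P^{\mathbb Z}$. It is therefore number rigid, has a cyclic factor, and has bounded number variance.

For $-1<s<0$, following simulations of Lelotte [Le], they conjecture that the $\mathsf{Wass}_1$ distance is finite for $\beta>\beta_0(s)$ and infinite for $\beta<\beta_0(s)$, with $\beta_0(s)>0$ [DD, Conjecture 2.8].

The best result I know for $-1<s<0$ is due to Pei [Pe] and concerns the periodic gas. For every $\beta$, each accumulation point of $(Q_N^{\rm per})$ is an ordered perturbed lattice with displacement variance $O(1/\beta)$ and exponential tails, and it satisfies the canonical Gibbs equations. That paper does not treat the interval gas, and it proves neither uniqueness nor convergence. It asks whether the periodic and interval gases have the same stationary limits [Pe, Section 7].

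For other exponents, uniqueness of Gibbs processes of finite energy is known at $s=0$ [As, CL], and convergence of the periodic gas is known for $0<s<1$ [Bou].

### 1.2 New results

Let $\Omega$ be the set of strictly increasing sequences $x=(x_j)_{j\in\mathbb Z}$ such that $x_j/j\to1$ as $|j|\to\infty$ and the series $\sum_{j\gg1}(x_j^{a-1}-|x_{-j}|^{a-1})$ converges. It is invariant under translation, reflection, shift of labels, and order-preserving changes of finitely many points. For finite $I\subset\mathbb Z$, the exterior potential is
$$W_I(z|x)=\lim_{L\to\infty}\sum_{|j|\le L,\ j\notin I}\big[g(z-x_j)-g(x_j)\big].\tag{1}$$
The $j$th term is $az\operatorname{sgn}(x_j)|x_j|^{a-1}+O(|j|^{a-2})$. So the limit exists locally uniformly in $z$ and is unaffected by bounded shifts of the cutoffs.

Let $\Gamma$ be the set of unlabelled configurations $\{x_j\}$ with $x\in\Omega$. A **Gibbs point process** is a random $\xi\in\Gamma$ satisfying the canonical Gibbs equations: for every bounded open interval $\Lambda$, given $\xi\setminus\Lambda$ and the number of points in $\Lambda$, these points have density proportional to
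$$\exp\Big(-\beta\Big[\sum_{i<j}g(z_i-z_j)+\sum_iW_I(z_i|x)\Big]\Big),\tag{2}$$
where $I$ is the set of their labels. No stationarity, moment or energy condition is imposed.

This definition includes the usual one with spatial cutoffs $|x_j|\le R$, used in [Pe]. Indeed, suppose that $x_j/j\to1$ and the spatial limit exists. Kronecker's lemma shows that the numbers of points in $(0,R]$ and $[-R,0)$ differ by $o(R^{1-a})$. Hence (1) converges to the same limit.

Put $\psi(t)=t^2+|t|^{2+a}$.

**Theorem 1.** *For every $a\in(0,1)$ and $\beta>0$ there is a stationary, mixing, centred sequence $(u_j)_{j\in\mathbb Z}$, with $j+u_j$ strictly increasing, for which the following holds. Let $P_\theta$, $\theta\in\mathbb R/\mathbb Z$, be the law of $\{j+\theta+u_j:j\in\mathbb Z\}$, and let $\bar P=\int_0^1P_\theta\,d\theta$.*

**(i) Classification.** *The Gibbs point processes are exactly the mixtures of the $P_\theta$. The parameter $\theta$ is a measurable function of the configuration, so the $P_\theta$ are mutually singular. The only stationary Gibbs point process is $\bar P$.*

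**(ii) Thermodynamic limits.** *In total variation on every bounded set,*
$$Q_{2n+1}\to P_0,\qquad Q_{2n}\to P_{1/2},\qquad Q_n^{\rm stat}\to\bar P,\qquad Q_n^{\rm per}\to\bar P .$$

**(iii) Sharp tails.** *There are $c_a>0$ and $C=C(a,\beta)$ such that*
$$\mathbb E\,e^{c_a\beta\psi(u_0)}\le19,\qquad \mathbb P(u_0\ge t)\ge e^{-Ct^{2+a}}\quad(t\ge1).$$
*The ordered points of $Q_n$ satisfy $Q_n\big(|z_i-i+\frac{n+1}2|\ge t\big)\le Ce^{-t^{2+a}/C}$ for all $n$, $i$ and $t\ge0$.*

**Corollary 2.** *For $-1<s<0$ and every $\beta>0$, the infinite-volume Riesz gas of [DD] is unique. For every $p<\infty$ it is at finite $\mathsf{Wass}_p$ distance from $P^{\mathbb Z}$ and from Lebesgue measure. It is number rigid, has a cyclic factor, and has bounded number variance.*

Thus [DD, Theorem 2.7] holds for all $-2<s<0$. The low-temperature half of [DD, Conjecture 2.8] is true, and the high-temperature half is false.

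We also strengthen the rigidity part of [DD, Theorem 2.1].

**Theorem 3.** *Let $\xi$ be a stationary point process on $\mathbb R$. If $\xi([0,L_n))-c_n$ is tight for some $L_n\to\infty$ and some constants $c_n$, then $\xi$ is number rigid.*

Finite $\mathsf{Wass}_1$ distance implies this hypothesis [DD, Remark 2.4]. The example in [DD, Remark 2.2] satisfies the hypothesis and has infinite $\mathsf{Wass}_1$ distance.

In this paper, "crystal" refers to broken translation symmetry, as in [AGL, DD]. I do not prove that the Bragg amplitude $\mathbb Ee^{2\pi iu_0}$ is nonzero at high temperature, and I do not address uniqueness for $s<-1$.

### 1.3 Method

The main tool is a comparison principle (Lemma 5). To order two Gibbs distributions stochastically, it suffices to order the *partial sums* of their boundary conditions. A sequence with positive drift has infinitely many sites beyond which all partial sums are nonnegative. So two Gibbs measures are ordered as soon as one is ahead of the other on average. The uniform background is a boundary condition of the same kind.

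Several ingredients come from earlier work. Convexity in ordered coordinates goes back to [BL]. That it bounds displacements for $-1<s<0$ is Pei's observation, and the existence of Gibbs limits of the periodic gas is also proved in [Pe]. We give an independent proof, using Maurey's concentration argument [Ma] to reach the sharp exponent. Recovering the phase and the particle number from averaged displacements is the idea of [DD].

## 2. Preliminaries

A function is *local* if it depends on finitely many coordinates. We write $\mu\preceq\tilde\mu$ if $\mu f\le\tilde\mu f$ for all bounded local $f$ that are increasing (coordinatewise nondecreasing). We use the following standard facts.

**(F1)** (Holley–Preston and FKG inequalities; see [KR].) If probability densities on $\mathbb R^m$ satisfy $\rho(z\wedge\tilde z)\tilde\rho(z\vee\tilde z)\ge\rho(z)\tilde\rho(\tilde z)$, then $\rho\preceq\tilde\rho$. If this holds with $\tilde\rho=\rho$, then $\rho$ is *associated*: bounded increasing functions have nonnegative covariance.

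**(F2)** Products, linear images and weak limits of log-concave probability measures are log-concave, and such measures have finite moments [Pr, Bor]. A real log-concave variable $Y$ satisfies $\mathbb P(Y\le\mathbb EY)\ge1/e$ [LV, Lemma 5.4]. If log-concave densities on $\mathbb R^m$ converge weakly to a law with a density, they converge in total variation [CS, Proposition 2].

**(F3)** Let $\rho\propto e^{-\beta H}$ be a probability density on a convex set. If $H(x)+H(y)-2H(\frac{x+y}2)\ge S$ for all $x\in A$ and $y\in B$, then $\rho(A)\rho(B)\le e^{-\beta S}$. This is the Prékopa–Leindler inequality [Pr] applied to $\rho1_A$, $\rho1_B$ and $e^{-\beta S/2}\rho$.

We work first with labelled configurations. For $x\in\Omega$ put
$$u_j=x_j-j,\qquad(\tau x)_j=x_{j+1}-1,$$
so that $\tau$ shifts the sequence $u$. We write $\mu+\varepsilon$ for the image of $\mu$ under $x\mapsto(x_j+\varepsilon)_j$.

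From now on $I=\{l,\dots,r\}$ is a finite interval of labels. Let $\mathcal F_{I^c}=\sigma(x_j:j\notin I)$ and $\mathcal T=\bigcap_I\mathcal F_{I^c}$. The kernel $\gamma_I(\cdot|x)$ keeps $x_j$ for $j\notin I$ and resamples the other points with density proportional to (2) on
$$x_{l-1}<z_l<\dots<z_r<x_{r+1}.$$
This density is log-concave, because $g$ is convex on $(0,\infty)$.

A **state** is a probability measure $\mu$ on $\Omega$ with $\mu\gamma_I=\mu$ for all $I$. Equivalently, $\mu(f|\mathcal F_{I^c})=\gamma_If$ for bounded $f$. Translations, $\tau$, and the reflection $(x_j)\mapsto(-x_{-j})$ map states to states.

If $\mu$ is a state and $\mathcal G\subset\mathcal T$, then almost every regular conditional law of $\mu$ given $\mathcal G$ is a state. This follows by applying $\mu(\gamma_If|\mathcal G)=\mu(f|\mathcal G)$ to a countable determining family of functions $f$.

For a bounded open interval $\Lambda$, let $\gamma^\Lambda$ be the kernel on $\Omega$ that resamples the points of $\Lambda$ inside $\Lambda$ according to (2), keeping their set of labels.

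**Lemma 4.** *A probability measure $\mu$ on $\Omega$ is a state if and only if $\mu\gamma^\Lambda=\mu$ for all $\Lambda$. In particular, forgetting the labels of a state gives a Gibbs point process.*

*Proof.* Let $\sigma_I(\cdot|x)$ be the conditional law of $x_I$ given $\mathcal F_{I^c}$. The set of labels in $\Lambda$ equals $I$ exactly when $\Lambda\subset(x_{l-1},x_{r+1})$ and $x_I\in\Lambda^I$. So $\mu\gamma^\Lambda=\mu$ means the following: for every $I$ and almost every $x$ with $\Lambda\subset(x_{l-1},x_{r+1})$, the restriction of $\sigma_I(\cdot|x)$ to $\Lambda^I$ is a multiple of that of $\gamma_I(\cdot|x)$.

This holds if $\sigma_I=\gamma_I$. For the converse, let $\Lambda$ increase to $(x_{l-1},x_{r+1})$ through intervals with rational endpoints. ∎

## 3. Comparison and uniqueness

A *boundary condition* is a pair of functions $p,q:(0,\infty)\to\mathbb R$, with $p$ nonincreasing, $q$ nondecreasing and $J=(p(0+),q(0+))$ nonempty. We require that some $V\in C(\bar J)\cap C^1(J)$ satisfies
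$$V'(z)=a\lim_{T\to\infty}\int_0^T\big[(q(t)-z)^{a-1}-(z-p(t))^{a-1}\big]dt .\tag{3}$$
For fixed $m$, let $\rho_{p,q}$ be the law of $m$ ordered points in $J$ with density proportional to $\exp(-\beta[\sum_{i<j}g(z_j-z_i)+\sum_iV(z_i)])$. We need two examples, both with $m=|I|$.

* If $p(t)=x_{l-\lceil t\rceil}$ and $q(t)=x_{r+\lceil t\rceil}$, then $\rho_{p,q}=\gamma_I(\cdot|x)$, as one sees by differentiating (1).
* If $p(t)=l-\frac12-t$ and $q(t)=r+\frac12+t$, then $V'(z)=(z-l+\frac12)^a-(r+\frac12-z)^a$, since $a<1$. So we can take $V(z)=\int_J|z-y|^ady$, and $\rho_{p,q}$ is the interval gas on $(l-\frac12,r+\frac12)$. We label its points by $I$ and call its law $\lambda_I$.

**Lemma 5 (comparison).** *Suppose that $\int_0^T(\tilde p-p)\ge0$ and $\int_0^T(\tilde q-q)\ge0$ for all $T>0$. Then $\rho_{p,q}\preceq\rho_{\tilde p,\tilde q}$. Moreover, each $\rho_{p,q}$ is associated.*

*Proof.* Letting $T\downarrow0$ shows that each endpoint of $\tilde J$ is at least the corresponding endpoint of $J$.

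We first compare the forces, by the classical Tomić–Weyl majorization argument. Fix $z\in J\cap\tilde J$. The function $\phi(r)=r^{a-1}$ is convex and decreasing, so
$$\phi(q-z)-\phi(\tilde q-z)\ge|\phi'(\tilde q-z)|\,(\tilde q-q),\qquad \phi(z-\tilde p)-\phi(z-p)\ge|\phi'(z-p)|\,(\tilde p-p).$$
Both weights $|\phi'(\cdot)|$ are bounded, nonnegative and nonincreasing in $t$. On $(0,T)$ they are therefore positive mixtures of indicators of intervals $(0,T')$. By hypothesis, both right sides have nonnegative integrals over $(0,T)$. Hence $V'\ge\tilde V'$, so $V-\tilde V$ is nondecreasing on $J\cap\tilde J$.

We now check (F1). Let $z\in J^m$ and $\tilde z\in\tilde J^m$ be strictly increasing vectors. Then $z\wedge\tilde z\in J^m$ and $z\vee\tilde z\in\tilde J^m$ are strictly increasing. We must show that passing from $(z,\tilde z)$ to this new pair does not increase the total energy.

For $i<j$, the two new separations have the same sum as $z_j-z_i$ and $\tilde z_j-\tilde z_i$, and they lie between these two numbers. By convexity of $g$, the pair energy does not increase.

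The one-body energy at $i$ changes only if $\tilde z_i<z_i$. In that case both points lie in $J\cap\tilde J$, and $V(\tilde z_i)+\tilde V(z_i)\le V(z_i)+\tilde V(\tilde z_i)$.

Taking equal boundary conditions gives association. ∎

**Proposition 6.** *Let $\mu,\tilde\mu$ be states. Suppose that they have a coupling $(X,\tilde X)$ such that $D=\tilde X-X$ almost surely satisfies*
$$\sum_{j=1}^kD_j\to+\infty\quad\text{and}\quad\sum_{j=1}^kD_{-j}\to+\infty .$$
*Then $\mu\preceq\tilde\mu$.*

*Proof.* Call $r\ge0$ a good right endpoint if $\sum_{j=1}^kD_{r+j}\ge0$ for all $k\ge1$. Call $l\le0$ a good left endpoint if $\sum_{j=1}^kD_{l-j}\ge0$ for all $k\ge1$. For every $n$, a minimizer of $r\mapsto\sum_{j=1}^rD_j$ over $r\ge n$ is good, and similarly on the left. So there are almost surely infinitely many good endpoints on each side.

Choose deterministic integers $0=R_0<R_1<\cdots$ such that $[R_m,R_{m+1})$ contains a good right endpoint with probability at least $1-2^{-m}$. Put
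$$I_r=\{-m,\dots,r\}\qquad\text{for }R_m\le r<R_{m+1}.$$
This is a deterministic sequence increasing to $\mathbb Z$. By Borel–Cantelli, almost surely infinitely many $I_r$ have two good endpoints.

Let $f$ be bounded, increasing and local. By Lemma 5, almost surely $\gamma_{I_r}f(X)\le\gamma_{I_r}f(\tilde X)$ for infinitely many $r$. Apply backward martingale convergence to each marginal separately. The two sides converge almost surely, along the whole sequence, to $\mu(f|\mathcal T)(X)$ and $\tilde\mu(f|\mathcal T)(\tilde X)$. These limits are therefore ordered, and taking expectations gives $\mu f\le\tilde\mu f$. ∎

Define the $\mathcal T$-measurable variable
$$\Theta(x)=\lim_{k\to\infty}\frac1k\sum_{j=1}^ku_j=\lim_{k\to\infty}\frac1k\sum_{j=1}^ku_{-j}\tag{4}$$
whenever both limits exist, are finite, and agree.

**Proposition 7.** *Assume that a state exists. Then there is a unique state $\mu_0$ with $\Theta=0$ almost surely. Under any state, $\Theta$ is almost surely defined, and $x-\Theta(x)$ has law $\mu_0$ and is independent of $\Theta$.*

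*The state $\mu_0$ is $\tau$-invariant, reflection invariant, mixing and associated, and $\mu_0(u_0)=0$. For every bounded measurable $f$,*
$$\|\gamma_If-\mu_0f\|_{L^1(\mu_0)}\to0\qquad\text{as }l\to-\infty,\ r\to\infty.\tag{5}$$

*Proof.* *Step 1: every state $\mu$ is $\tau$-invariant.* Let $X\sim\mu$ and $\varepsilon>0$. For $D=\tau X+\varepsilon-X$, the two sums in Proposition 6 telescope to $u_{k+1}-u_1+\varepsilon k$ and $u_0-u_{-k}+\varepsilon k$. They tend to $+\infty$, because $u_j=o(|j|)$ on $\Omega$. The same argument applies to $X-(\tau X-\varepsilon)$. Hence
$$\tau\mu-\varepsilon\preceq\mu\preceq\tau\mu+\varepsilon .$$
Letting $\varepsilon\downarrow0$ shows that $\mu$ and $\tau\mu$ agree on bounded continuous increasing local functions. These functions determine the law.

*Step 2: $\Theta$ is defined almost surely.* Let $\mu^x$ be the conditional law of $\mu$ given $\mathcal T$. For almost every $x$ it is a state, hence $\tau$-invariant. By backward martingale convergence, its $x_0$-marginal is the weak limit of the $x_0$-marginals of $\gamma_{\{-n,\dots,n\}}(\cdot|x)$. By (F2) this marginal is log-concave, so $u_0\in L^1(\mu^x)$. Birkhoff's theorem for $\tau$ and $\tau^{-1}$ gives (4) almost surely under $\mu^x$, hence under $\mu$.

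*Step 3: uniqueness.* Suppose that $\Theta=0$ almost surely under two states $\mu$ and $\tilde\mu$. Proposition 6, with any coupling, gives $\tilde\mu-\varepsilon\preceq\mu\preceq\tilde\mu+\varepsilon$ for all $\varepsilon>0$. So $\mu=\tilde\mu$.

Now condition an arbitrary state on $\Theta=\theta$ and translate it by $-\theta$. For almost every $\theta$ this gives a state with $\Theta=0$. This proves the existence of $\mu_0$ and the assertion about $x-\Theta(x)$.

*Step 4: properties.* Uniqueness gives reflection invariance. Conditioning $\mu_0$ on a tail event of positive probability gives a state with $\Theta=0$, which must be $\mu_0$. So $\mathcal T$ is $\mu_0$-trivial.

It follows that $\gamma_{\{-n,\dots,n\}}f\to\mu_0f$ almost surely and in $L^1$. This gives association, by Lemma 5. It also gives (5), since the norm in (5) is nonincreasing in $I$. Mixing follows from (5), because a distant shift of a local function is $\mathcal F_{I^c}$-measurable. Finally, $u_0\in L^1(\mu_0)$ by Step 2, and its mean is $\Theta=0$. ∎

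## 4. Displacement bounds and the periodic gas

For $r,r'>0$ put $\Delta(r,r')=g(r)+g(r')-2g(\frac{r+r'}2)\ge0$. By convexity, $\Delta(r,r')$ increases as $r'$ moves away from $r$. Also $g''(r)=a(1-a)r^{a-2}$. Replacing $r'$ by $r\pm\delta$, we obtain
$$\Delta(r,r')\ge\tfrac14a(1-a)(2L)^{a-2}\delta^2\qquad\text{if }r\le L\text{ and }0\le\delta\le\min(L,|r-r'|).\tag{6}$$

**Lemma 8.** *Let $M\ge1$ and $t>0$. Let $x_0<\dots<x_m$ and $y_0<\dots<y_m$, and put $d=y-x$. Suppose that $d_0-d_m\ge t$ and*
$$x_j-x_0\le Mj,\qquad x_m-x_{m-j}\le Mj\qquad(0\le j\le m).\tag{7}$$
*Then, for some $c=c(a,M)>0$,*
$$S:=\sum_{0\le i<j\le m}\Delta(x_j-x_i,\,y_j-y_i)\ge c\,\psi(t).$$

*Proof.* Let $\ell=\lceil t/(4M)\rceil$. Since $t\le x_m-x_0\le Mm$, we have $\ell\le m$. For $0\le j<\ell$, the ordering of $y$ and (7) give
$$d_j\ge d_0-t/4,\qquad d_{m-j}\le d_m+t/4\le d_0-3t/4.$$
Let $v_j=\min\{t/2,\,(d_j-d_0+3t/4)_+\}$. Then $v=t/2$ on the first $\ell$ labels and $v=0$ on the last $\ell$ labels. Moreover $|v_i-v_j|\le\min(t/2,|d_i-d_j|)$.

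Put $n_k=2^k\ell$ and $B_k=\{0,\dots,m\}\cap[0,n_k)$. Let $\bar v_k$ be the average of $v$ over $B_k$. If $k\ge1$ and $B_k\ne B_{k-1}$, both sets have at least $n_k/2$ elements. Cauchy–Schwarz then gives
$$(\bar v_k-\bar v_{k-1})^2=\Big(\frac{1}{|B_k||B_{k-1}|}\sum_{\substack{i\in B_{k-1}\\ j\in B_k\setminus B_{k-1}}}(v_j-v_i)\Big)^2\le\frac4{n_k^2}\sum_{\substack{i\in B_{k-1}\\ j\in B_k\setminus B_{k-1}}}(v_j-v_i)^2 .$$
For these pairs, $x_j-x_i\le Mn_k$ and $|v_j-v_i|\le t/2\le Mn_k$. So (6) applies with $L=Mn_k$ and $\delta=|v_j-v_i|$. It yields $(\bar v_k-\bar v_{k-1})^2\le Cn_k^{-a}S$, with $C=C(a,M)$.

Take square roots and sum over $k$. The geometric series converges because $a>0$. The average $\bar v$ over all labels therefore satisfies $|t/2-\bar v|\le C'\ell^{-a/2}\sqrt S$. The same argument from the other end gives $|\bar v|\le C'\ell^{-a/2}\sqrt S$. Hence $S\ge c't^2\ell^a$. Since $\ell\ge\max(1,t/(4M))$, the lemma follows. ∎

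Let $\mathcal C_N$ be the set of strictly increasing sequences with $x_{j+N}=x_j+N$ and $\bar u:=\frac1N\sum_{j=0}^{N-1}u_j=0$. It is a bounded convex set of dimension $N-1$. Let $\nu_N$ be the probability measure on $\mathcal C_N$ with density proportional to $e^{-\beta H_N}$. It is log-concave. It is also $\tau$-invariant, since $\tau$ permutes $u_0,\dots,u_{N-1}$ cyclically and preserves $H_N$. In particular $\nu_N(u_j)=0$.

**Lemma 9.** *There is $c_a>0$ such that, for all $N\ge2$ and all $m$,*
$$\nu_N\big(e^{c_a\beta\psi(u_0-u_m)}\big)\le19,\qquad\nu_N\big(e^{c_a\beta\psi(u_0)}\big)\le19.$$

*Proof.* By periodicity we may assume $1\le m<N$. The gaps form a positive stationary sequence of mean one. By the maximal ergodic inequality, each of the two families of conditions in (7), with $M=8$, fails with probability at most $1/8$.

Let $A$ be the event that (7) holds with $M=8$ and $u_0-u_m\le0$. By (F2), $\nu_N(A)\ge\frac1e-\frac14>\frac19$. Let $B=\{u_0-u_m\ge t\}$. Since $g$ and $g_N-g$ are convex on $(0,N)$, Lemma 8 gives
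$$H_N(x)+H_N(y)-2H_N\big(\tfrac{x+y}2\big)\ge c\,\psi(t)\qquad(x\in A,\ y\in B).$$
By (F3), $\nu_N(B)\le9e^{-c\beta\psi(t)}$.

The variable $u_m-u_0=u_m-u_N$ has the law of $u_0-u_{N-m}$. Hence $\nu_N(|u_0-u_m|\ge t)\le18e^{-c\beta\psi(t)}$. Integrating gives the first bound with $c_a=c/2$. The second follows from Jensen's inequality, because $u_0=\frac1N\sum_{m=0}^{N-1}(u_0-u_m)$. ∎

Once a state is known to exist, we take the sequence $(u_j)$ of Theorem 1 to be the displacements under $\mu_0$. Thus $P_\theta$ is the unlabelled version of $\mu_\theta:=\mu_0+\theta$. By $\tau$-invariance, it depends only on $\theta$ modulo $1$.

**Proposition 10.** *States exist, $\mu_0(e^{c_a\beta\psi(u_0)})\le19$, and $Q_N^{\rm per}\to\bar P$ in total variation on bounded sets.*

*Proof.* *A labelled periodic gas.* Let $w(t)=\frac12\int_0^1e^{-|t-v|}dv$. This probability density is log-concave, its logarithm is $1$-Lipschitz, and $\sum_{k\in\mathbb Z}w(t+k)=1$. Let $Y^N\sim\nu_N$ and $Z\sim w$ be independent, and put $X^N=Y^N+Z$. One period of $X^N$ has the log-concave density proportional to $e^{-\beta H_N}w(\bar u)$.

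Shifting the labels of a configuration by one changes $\bar u$ by one, and it preserves $H_N$ and Lebesgue measure. Summing over labellings shows that the set $\{X^N_j\}$ has law $Q_N^{\rm per}$.

*Compactness.* Let $\kappa=(1-a)/2$ and $A_N=\sup_j|X^N_j-j|/(1+|j|)^\kappa$. By Lemma 9, every moment of $X_j^N-j$ is bounded uniformly in $j$ and $N$. A union bound shows that $(A_N)$ is tight.

From any subsequence we can therefore extract one along which $(Y^N,Z,A_N)$ converges in law. By Skorokhod's theorem we may assume that it converges almost surely. Write $X=Y+Z$ for the limit of $X^N$, where $Y$ and $Z$ are independent. The sequence $X$ is nondecreasing, and $X_j-j=O(|j|^\kappa)$. So it satisfies all the conditions defining $\Omega$, except possibly strict monotonicity.

*The limit is a state.* Fix $I$ and let $N>|I|$. Condition on $X^N_j$ for $j\notin I+N\mathbb Z$. On the simplex $X^N_{l-1}<z_l<\dots<z_r<X^N_{r+1}$, the conditional density of $X^N_I$ is proportional to
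$$w(\bar u)\exp\Big(-\beta\Big[\sum_{i<j}g_N(z_j-z_i)+\sum_iW^N(z_i)\Big]\Big),$$
where
$$W^N(z)=\lim_{L\to\infty}\sum_{|j|\le L,\ j\notin I+N\mathbb Z}\big[g(z-X^N_j)-g(X_j^N)\big].$$
Almost surely $\sup_NA_N<\infty$. So, uniformly in $N$ and in bounded $z$,
$$g(z-X_j^N)-g(X_j^N)=az\operatorname{sgn}(j)|j|^{a-1}+O(|j|^{-1-\kappa})\qquad(j\neq0).$$
The symmetric sum of the leading terms over the omitted labels $(I+N\mathbb Z)\setminus I$ is
$$az\sum_{i\in I}\sum_{k\ge1}\big[(kN+i)^{a-1}-(kN-i)^{a-1}\big]=O(N^{a-2}).$$
Dominated convergence for the remainders now gives $W^N\to W_I(\cdot|X)$ locally uniformly. Also $g_N\to g$ locally uniformly, and $\log w(\bar u)$ varies by $O(1/N)$ on the simplex.

The conditional laws thus converge weakly to $\gamma_I(\cdot|X)$, which we interpret as a point mass if $X_{l-1}=X_{r+1}$. Hence $\mathbb Ef(X)=\mathbb E\gamma_If(X)$ for bounded continuous local $f$, and so for all bounded measurable $f$. If $j,j+1\in I$, this gives
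$$\mathbb P(X_j=X_{j+1})=\mathbb P(X_{l-1}=X_{r+1}),$$
which tends to $0$ as $I\uparrow\mathbb Z$. So $X\in\Omega$ almost surely, and its law is a state.

*The moment bound.* By Proposition 7, $X-\Theta(X)\sim\mu_0$. Differences of displacements are unchanged by translation, so Lemma 9 and Fatou's lemma give $\mu_0(e^{c_a\beta\psi(u_0-u_m)})\le19$ for all $m$. Under $\mu_0$ we have $u_0=\lim_k\frac1k\sum_{m=1}^k(u_0-u_m)$. Jensen's inequality and Fatou's lemma give the bound for $u_0$.

*Identification of the limit.* The variable $\Theta(X)=\Theta(Y)+Z$ is uniform modulo $1$, because $Z$ is uniform modulo $1$ and independent of $Y$. By Proposition 7, the set $\{X_j\}$ has law $\bar P$.

The finite-dimensional marginals of a state have densities. By (F2), those of $X^N$ converge to those of $X$ in total variation. Any bounded set lies in $(X_{-k},X_k)$ with probability tending to one as $k\to\infty$. So the point processes converge in total variation on bounded sets. The limit $\bar P$ does not depend on the subsequence, so the whole sequence converges. ∎

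## 5. The interval gas: proof of Theorem 1(ii) and (iii)

Consider the $\mathcal F_{I^c}$-measurable event
$$G_I=\Big\{\sum_{j=1}^ku_{r+j}\ge\tfrac12\ \text{ and }\ \sum_{j=1}^ku_{l-j}\ge\tfrac12\ \text{ for all }k\ge1\Big\}.$$

**Lemma 11.** *For every $\varepsilon>0$, we have $b_\varepsilon:=\inf_I\mu_\varepsilon(G_I)>0$. For every bounded increasing function $f$ of $x_I$,*
$$\lambda_If\le\mu_\varepsilon(f\mid G_I).\tag{8}$$

*Proof.* Under $\mu_\varepsilon$ we have $\Theta=\varepsilon>0$. So there is $k_0$ such that each of the two events $\{\sum_{j=1}^ku_{\pm j}\ge\frac12\text{ for all }k>k_0\}$ has probability at least $\frac12$.

Also $\eta:=\mu_\varepsilon(u_0\ge\frac12)>0$. Indeed, for large $n$ the event $\{x_{n+1}>1\}$ has positive probability, and on it $\gamma_{\{0,\dots,n\}}(u_0\ge\frac12\,|\,x)>0$.

The event $G_I$ contains the intersection of shifts of the two events above with the $2k_0$ events $\{u_{r+j}\ge\frac12\}$ and $\{u_{l-j}\ge\frac12\}$, $1\le j\le k_0$. Each of these is a countable intersection of increasing local events. Association and $\tau$-invariance give $\mu_\varepsilon(G_I)\ge\eta^{2k_0}/4$.

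Let $\chi(t)=\lceil t\rceil-\frac12-t$, so that $|\int_0^T\chi|\le\frac12\min(T,1)$. Subtracting the boundary condition of $\lambda_I$ from that of $\gamma_I(\cdot|x)$ gives $u_{r+\lceil t\rceil}+\chi(t)$ on the right and $u_{l-\lceil t\rceil}-\chi(t)$ on the left. For $x\in G_I$, the integrals of $u_{r+\lceil t\rceil}$ and $u_{l-\lceil t\rceil}$ over $(0,T)$ are at least $\frac12\min(T,1)$.

So Lemma 5 gives $\lambda_If\le\gamma_If(x)$ on $G_I$. Integrating against $\mu_\varepsilon(\cdot|G_I)$ proves (8), because $G_I\in\mathcal F_{I^c}$. ∎

**Convergence.** Let $f$ be bounded, continuous, increasing and local. For large $I$, (8) gives
$$\lambda_If\le\mu_\varepsilon f+b_\varepsilon^{-1}\|\gamma_If-\mu_\varepsilon f\|_{L^1(\mu_\varepsilon)} .$$
By (5), translated by $\varepsilon$, the last term vanishes as $l\to-\infty$ and $r\to\infty$. Letting $\varepsilon\downarrow0$ gives $\limsup\lambda_If\le\mu_0f$. Reflection gives $\liminf\lambda_If\ge\mu_0f$.

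Hence the finite-dimensional marginals of $\lambda_I$ converge weakly to those of $\mu_0$. The measure $\lambda_I$ is log-concave, since its $V'$ is increasing. By (F2), the marginals converge in total variation. As in Proposition 10, the point processes converge to $P_0$ in total variation on bounded sets, whatever the rates at which $l\to-\infty$ and $r\to\infty$.

After forgetting labels, $Q_{2n+1}$ is $\lambda_{\{-n,\dots,n\}}$ and $Q_{2n}$ is $\lambda_{\{-n,\dots,n-1\}}+\frac12$. This gives the first two limits in (ii).

Under $Q_n^{\rm stat}$, the tile containing the origin carries $\lambda_{\{l,\dots,l+n-1\}}+\theta$. Here $l$ is uniform on $\{-n+1,\dots,0\}$, and $\theta$ is independent of $l$ and uniform on $[-\frac12,\frac12)$. Both ends of the tile go to infinity in probability, so $Q_n^{\rm stat}\to\bar P$. Together with Proposition 10, this proves (ii).

**Tails.** The exponential moment is in Proposition 10. Taking $\varepsilon=1$ in (8), we get
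$$\lambda_I(u_i\ge t)\le b_1^{-1}\mu_0(u_0\ge t-1)\qquad(i\in I).\tag{9}$$
Together with reflection, this gives the uniform bound for $Q_n$.

For the lower bound, take $I=\{0,\dots,n-1\}$. The energy of $\lambda_I$ has oscillation at most $2n^{2+a}$. So all $n$ points lie in the right half of the interval with probability at least $2^{-n}e^{-2\beta n^{2+a}}$. On that event $u_0\ge(n-1)/2$. With $n=\lceil2t+3\rceil$, (9) gives
$$\mu_0(u_0\ge t)\ge b_12^{-n}e^{-2\beta n^{2+a}}\ge e^{-Ct^{2+a}}\qquad(t\ge1).$$
This proves (iii). ∎

## 6. Unlabelled processes: proof of Theorem 1(i)

It remains to show that every Gibbs point process can be labelled compatibly with resampling.

**Proposition 12.** *Every Gibbs point process $P$ is obtained from a state by forgetting the labels.*

*Proof.* For $x\in\Omega$ let $K(x)=\min\{j:x_j\ge0\}$. The map $x\mapsto(\{x_j\},K(x))$ identifies $\Omega$ with $\Gamma\times\mathbb Z$. For $M\ge2$ define
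$$E_M=\big\{x_K\le M,\ \text{ and }\ j/2-M\le x_{K+j}\le x_K+Mj\ \text{ for all }j\ge0\big\}.$$
This event does not depend on the labelling. Since $x_j/j\to1$, we have $P(E_M)\to1$ as $M\to\infty$.

Let $\xi\sim P$ and $R>0$. Let $\mathcal G_R$ be generated by $\xi\setminus(-R,R)$ and the number of points in $(-R,R)$. Label $\xi$ so that $x_0$ is the last point in $(-\infty,-R]$. The labelled exterior configuration is then $\mathcal G_R$-measurable. Let $k_R$ be the smallest conditional median of $K$ given $\mathcal G_R$. We claim that the family $(K-k_R)_{R>0}$ is tight.

Fix an integer $t>4M$. Let $x,y\in E_M$ have the same $\mathcal G_R$-data, with $i:=K(x)\ge K(y)+t$. Then $y_i\ge t/2-M$ and $x_i\le M$, so $y_i-x_i\ge t/2-2M$.

Since $x_j-Mj\to-\infty$, there are arbitrarily large $m$ with $x_m-Mm\le x_j-Mj$ for all $i\le j\le m$. Choose one so large that $x_m=y_m$. Then Lemma 8 applies to the labels $i,\dots,m$. The energy $H$ in (2) therefore satisfies
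$$H(x)+H(y)-2H\big(\tfrac{x+y}2\big)=\sum_{j<j'}\Delta(x_{j'}-x_j,\,y_{j'}-y_j)\ge c(a,M)\,\psi(t/2-2M).$$
The sum is over all pairs of integers; pairs of exterior points contribute zero.

Put $\delta_M(t)=e^{-c(a,M)\beta\psi(t/2-2M)}$. By (F3), for every integer $k$,
$$P(E_M,\,K\ge k+t\mid\mathcal G_R)\;P(E_M,\,K\le k\mid\mathcal G_R)\le\delta_M(t).$$
Use this with $k=k_R$ and with $k=k_R-t$. On the event $\{P(E_M^c|\mathcal G_R)\le\frac14\}$ we obtain $P(E_M,\,|K-k_R|\ge t\mid\mathcal G_R)\le8\delta_M(t)$. By Markov's inequality,
$$P(|K-k_R|\ge t)\le5P(E_M^c)+8\delta_M(t).$$
Choosing first $M$ and then $t$ large proves the claim.

Let $\mu^{(R)}$ be the law of $(x_{j+k_R})_{j}$. If $\Lambda\subset(-R,R)$, resampling in $\Lambda$ preserves $P$ and does not change the $\mathcal G_R$-data. So $\mu^{(R)}\gamma^\Lambda=\mu^{(R)}$.

On $\Gamma\times\mathbb Z$, each $\mu^{(R)}$ has first marginal $P$, and the second marginals are tight by the claim. The densities of the $\mu^{(R)}$ with respect to $P\otimes(\text{counting measure})$ are at most one, hence bounded in $L^2$. Take a sequence $R\to\infty$ along which they converge weakly in $L^2$.

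By tightness, the limit defines a probability measure $\mu$, and $\mu^{(R)}F\to\mu F$ for every bounded measurable $F$. So $\mu$ has first marginal $P$ and is invariant under every $\gamma^\Lambda$. By Lemma 4 it is a state. ∎

By Propositions 7 and 12, every Gibbs point process is a mixture of the $P_\theta$. The converse follows from Lemma 4.

A shift of labels changes $\Theta$ by an integer. So $\Theta$ modulo $1$ is a function of the unlabelled configuration, and it equals $\theta$ almost surely under $P_\theta$. The mixing measure is therefore unique, and translations rotate it. A mixture is thus stationary exactly when its mixing measure is uniform. This completes the proof of Theorem 1. ∎

### Proof of Corollary 2

The Riesz gases of [DD] are the accumulation points of $(Q_n^{\rm stat})$ in a topology stronger than the weak one. By Theorem 1(ii), they all equal $\bar P$. The cyclic factor is given by Theorem 1(i).

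Let $U$ be uniform on $[0,1]$ and independent of $u$. By the ergodic theorem, the stationary matching $j+U\mapsto j+U+u_j$ has $p$-cost $\mathbb E|u_0|^p<\infty$ per unit length. Sending the unit cell centred at $j+U$ to the same point transports Lebesgue measure at cost at most $\mathbb E(|u_0|+\frac12)^p$.

Number rigidity follows from [DD, Theorem 2.1]. In fact it holds for every Gibbs point process. If an interval contains the labels $l,\dots,r$, then (4) gives
$$r-l+1=1+\lim_{k\to\infty}\frac1k\sum_{j=1}^k(x_{r+j}-x_{l-j}-2j),$$
and the right side depends only on the unlabelled exterior.

Finally, let $K_b=\min\{j:x_j\ge b\}$. Since $K_b\le j$ exactly when $x_j\ge b$, stationarity of $u$ gives
$$\mu_0(|K_b-b|\ge t+1)\le\mu_0(|u_0|\ge t)\qquad(t>0).$$
The number of points in $[b,b')$ is $K_{b'}-K_b$. So every moment of the discrepancy $\xi([b,b'))-(b'-b)$ is bounded uniformly in $b,b'$, under every $P_\theta$ and hence under $\bar P$. ∎

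## 7. Proof of Theorem 3

The proof uses an exchangeable pair, in the spirit of Röllin and Ross [RR].

Every bounded set lies in an interval, so by stationarity it suffices to treat $A=[0,b)$. Let $\xi'$ be a conditionally independent copy of $\xi$ given the configuration outside $A$. The pair $(\xi,\xi')$ is exchangeable.

Suppose that $\xi(A)$ is not determined by the exterior. Then, for some integer $k\ge1$, the functions
$$h_\pm(\xi)=\mathbb P\big(\xi'(A)=\xi(A)\pm k\mid\xi\big)$$
have positive mean. By exchangeability, $\mathbb E[h_+G]=\mathbb E[h_-G]$ for every bounded function $G$ of the exterior. Likewise, for every bounded interval $J\supset A$ and every bounded $F$,
$$\mathbb E\big[h_+F(\xi(J))\big]=\mathbb E\big[h_-F(\xi(J)-k)\big].\tag{10}$$

Let $T$ be translation by $-b$, and let $\mathcal I$ be its invariant $\sigma$-field. A bounded invariant function is almost surely a function of the exterior of $A$: approximate it in $L^1$ by functions of bounded windows, and translate these windows away from $A$. Hence $\mathbb E[h_+|\mathcal I]=\mathbb E[h_-|\mathcal I]=:\bar h$, with $0\le\bar h\le1$ and $\mathbb E\bar h>0$.

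Put $D_n=\xi([0,L_n))-c_n$. By (10) and stationarity,
$$\mathbb E\big[h_+(T^i\xi)\arctan D_n\big]=\mathbb E\big[h_-(T^i\xi)\arctan(D_n-k)\big]\qquad(0\le i<\lfloor L_n/b\rfloor).$$
Average over $i$ and apply the $L^1$ ergodic theorem. This gives
$$\mathbb E\big[\bar h\,\big(\arctan D_n-\arctan(D_n-k)\big)\big]\to0 .$$
On the other hand, for every $M$ this expectation is at least
$$\min_{|y|\le M}\big(\arctan y-\arctan(y-k)\big)\cdot\big(\mathbb E\bar h-\mathbb P(|D_n|>M)\big).$$
By tightness, for large $M$ this is bounded below by a positive constant independent of $n$. This is a contradiction. ∎

## References

* [AGL] M. Aizenman, S. Goldstein, J. L. Lebowitz, *Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems*, J. Stat. Phys. 103 (2001).
* [AM] M. Aizenman, P. A. Martin, *Structure of Gibbs states of one dimensional Coulomb systems*, Comm. Math. Phys. 78 (1980).
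* [As] T. Assiotis, *Uniqueness for DLR equations of* $\mathsf{Sine}_\beta$, arXiv:2609.06832.
* [BL] H. J. Brascamp, E. H. Lieb, *Some inequalities for Gaussian measures and the long-range order of the one-dimensional plasma*, in Functional Integration and its Applications, Clarendon Press, 1975.
* [Bor] C. Borell, *Convex measures on locally convex spaces*, Ark. Mat. 12 (1974).
* [Bou] J. Boursier, *Decay of correlations and thermodynamic limit for the circular Riesz gas*, arXiv:2209.00396.
* [CL] S. Chabredier, T. Leblé, *DLR variational principle for the one-dimensional log-gas and another proof of existence of Sine-beta*, arXiv:2611.19271.
* [CS] M. Cule, R. Samworth, *Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density*, Electron. J. Stat. 4 (2010).
* [DD] D. Dereudre, R. Digneaux, *Rigidity of one-dimensional point processes via optimal transport*, arXiv:2510.17257.
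* [KR] S. Karlin, Y. Rinott, *Classes of orderings of measures and related correlation inequalities I*, J. Multivariate Anal. 10 (1980).
* [Ku] H. Kunz, *The one-dimensional classical electron gas*, Ann. Phys. 85 (1974).
* [Le] R. Lelotte, *Phase transitions in one-dimensional Riesz gases with long-range interaction*, arXiv:2309.08951.
* [LV] L. Lovász, S. Vempala, *The geometry of logconcave functions and sampling algorithms*, Random Structures Algorithms 30 (2007).
* [Ma] B. Maurey, *Some deviation inequalities*, Geom. Funct. Anal. 1 (1991).
* [Pe] Y. R. Pei, *Uniform displacement bounds and Gibbs limits for periodic one-dimensional Riesz gases*, arXiv:2609.28503.
* [Pr] A. Prékopa, *On logarithmic concave measures and functions*, Acta Sci. Math. (Szeged) 34 (1973).
* [RR] A. Röllin, N. Ross, *Local limit theorems via Landau–Kolmogorov inequalities*, Bernoulli 21 (2015).
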